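# On the realisation conjecture for symmetric quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keller and Liu have characterised the cluster categories of quivers with potential among triangulated categories. We determine these categories when the quiver is connected and symmetric: they are exactly the singularity categories of the isolated compound Du Val singularities admitting a crepant resolution. In particular, every connected finite-dimensional Jacobian algebra of a symmetric quiver is the contraction algebra of a smooth threefold flop. This proves the finite-dimensional realisation conjecture of Brown and Wemyss for any number of vertices.

## 1. Introduction

### 1.1. Overview

Keller–Liu's variant [KL] of Amiot's conjecture [A2] reduces the classification of 2-Calabi–Yau dg categories with a cluster-tilting object to that of Jacobi-finite quivers with potential. We solve the latter problem for symmetric quivers, by showing that all such potentials come from the birational geometry of threefolds. This yields a characterisation of the singularity categories of smooth flops in which no commutative ring appears.

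### 1.2. Cluster categories and threefold flops

Amiot [A1] associates with each Jacobi-finite quiver with potential $(Q,W)$ a 2-Calabi–Yau category $\mathcal C_{Q,W}$. The quivers used to categorify cluster algebras have neither loops nor 2-cycles. Symmetric quivers form the opposite extreme.

Geometry provides examples. Let $R$ be a complete local isolated compound Du Val (cDV) singularity with a crepant resolution. By Van den Bergh [V], the resolution gives a cluster-tilting object in the singularity category $\mathcal D_{sg}(R)$. Its endomorphism algebra is the *contraction algebra* of Donovan–Wemyss [DW]. It is the Jacobian algebra of a symmetric quiver, and it determines $R$ [HK, JM, JKM].

### 1.3. The realisation conjecture

Brown–Wemyss [BW1] conjectured that every finite-dimensional Jacobian algebra with one vertex is a contraction algebra. They proved this for the potentials of types $A$ and $D$, and later classified the contraction algebras of irreducible flops [BW3]. Type $E$ is treated in Bi's recent preprint [Bi]. We claim no novelty for one vertex, although our proof covers this case.

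For several vertices, Zhang [Z] realised the potentials of type $A$ on the doubled quiver $A_n$ with loops. For general symmetric quivers, Davison [D] showed that the BPS invariants of finite-dimensional Jacobian algebras behave like those of flops.

### 1.4. Organisation and outline of this paper

Section 3 collects the results we quote. In section 4, we show that a cluster category with symmetric quiver has finitely many cluster-tilting objects. We choose one which is extremal in the Grothendieck group. Its quiver turns out to be a star, and its potential is standard away from the centre.

In section 5, we develop two tools for such *star potentials*: flows which simplify them, and a criterion for infinite dimension. The criterion uses rigid solutions of the Deligne–Simpson problem instead of Golod–Shafarevich estimates. In section 6, we deduce normal forms.

**Theorem A** (=Theorem 6.1.1). *The cluster category of a reduced Jacobi-finite potential on a connected symmetric quiver has a cluster-tilting object whose endomorphism algebra is given by a star potential of one of two explicit types.*

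In section 7, we construct a Calabi–Yau threefold from each normal form and contract a tree of rational curves in it. In section 8, we obtain the main results.

**Theorem B** (=Theorem 8.1.1). *Let $\mathcal C$ be a Karoubian, Hom-finite triangulated category over $\mathbb C$ with a basic cluster-tilting object $T$ whose endomorphism algebra is connected. The following are equivalent.*

- i) *$\mathcal C$ is triangle equivalent to $\mathcal D_{sg}(R)$ for a complete local isolated cDV singularity $R$ admitting a crepant resolution.*
- ii) *$\mathcal C$ has a dg enhancement with a right 2-Calabi–Yau structure, and the indecomposable summands of $T$ are linearly independent in $K_0(\mathcal C)$.*

**Theorem C** (=Corollary 8.1.2). *Every connected finite-dimensional Jacobian algebra of a symmetric quiver is a contraction algebra.*

Several ingredients are borrowed. The arms of our stars are the potentials of Cachazo–Katz–Vafa [CKV]. The gluing in section 7.1 goes back to Ferrari [F] and Brown–Wemyss [BW2]. The flows follow the homotopy method of Moser and Mather, cf. [HZ]. Semisimple deformations of contraction algebras appear in [HT]. The extremal choice is inspired by the existence of a Cartan matrix of finite type in each finite Weyl groupoid [HV]. The contractibility criterion of section 7.3 was conjectured in [BW2], cf. also [HK]. We need it as a tool and include a proof.

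## 2. Notations

The ground field is $\mathbb C$. Quivers are finite and may have loops and 2-cycles. A quiver is *symmetric* if it has as many arrows $i\to j$ as arrows $j\to i$, for all $i$ and $j$. Paths are composed like maps, and $\mathfrak m$ is the ideal generated by the arrows.

We put $\operatorname{Tr}(A)=A/[A,A]$ and write $\equiv$ for equality in this space. A *potential* is a formal linear combination of cycles of length at least 2, up to rotation. It is *reduced* if it has order at least 3. We write $J(W)$ for the completed Jacobian algebra. If the arrows carry weights, a potential $g$ has *weight $\ge w$* if all its cycles do, and $g_w$ is its component of weight $w$.

A potential in two loops $x,y$ is *symmetrised* if it is a formal combination of the coefficients of the powers of $s$ in the $(x+sy)^n$. Let $h_n$ be the sum of all words of weight $n$, where $x$ has weight 2 and $y$ has weight 1. We have $h_n=yh_{n-1}+xh_{n-2}=h_{n-1}y+h_{n-2}x$, and we put
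$$K=K(x,y)=\begin{pmatrix}y&x\\1&0\end{pmatrix},\quad\text{so that}\quad K^n=\begin{pmatrix}h_n&h_{n-1}x\\h_{n-1}&h_{n-2}x\end{pmatrix}.$$
Both $h_n$ and $\operatorname{tr}K^n$ are symmetrised, since a cyclic word of weight $n$ with $r$ rotational symmetries occurs $n/r$ times in $\operatorname{tr}K^n$.

## 3. Preliminaries

### 3.1. Potentials

Suppose that the terms of length two of $W$ in a family $u$ of loops form a non-degenerate quadratic form. By the splitting lemma [DWZ, BW1], substituting for $u$ the unique solution of $\partial_uW=0$ does not change $J(W)$. We say that we *eliminate* $u$. We also use the inverse operation.

Let $I$ be the closed Jacobian ideal. Then $J(W)$ is finite-dimensional if and only if, for some $N$,
$$\mathfrak m^N\subseteq I+\mathfrak m^{N+1}.\tag{3.1.1}$$
This is a Zariski open condition on finitely many coefficients of $W$. It holds when $N$ is the Loewy length of $J(W)$. In that case, changing the terms of length at least $N+2$ does not change $I$. We refer to this as *determinacy*.

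### 3.2. Reminders on cluster categories

**Theorem 3.2.1** ([KL, Theorem 6.2.1], [T, Theorem D]). *The canonical dg enhancement of $\mathcal C_{Q,W}$ carries a right 2-Calabi–Yau structure. Conversely, let $\mathcal C$ be a Karoubian, Hom-finite triangulated category with such an enhancement, and let $T$ be any basic cluster-tilting object. Then there are a reduced Jacobi-finite $(Q,W)$ and a triangle equivalence $\mathcal C_{Q,W}\to\mathcal C$ taking the canonical cluster-tilting object to $T$.*

Let $\Gamma$ be the Ginzburg dg algebra. The presentation $\mathcal C_{Q,W}=\operatorname{per}\Gamma/\operatorname{pvd}\Gamma$ shows that $K_0(\mathcal C_{Q,W})$ is the cokernel of the antisymmetrised adjacency matrix of $Q$, cf. [P]. Thus $Q$ is symmetric if and only if this group has rank $|Q_0|$. All basic cluster-tilting objects have $|Q_0|$ indecomposable summands, and these generate $K_0$. So if one of them has a symmetric quiver, all do, and each gives a basis of $K_0$.

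Let $T=\bigoplus T_i$ be basic cluster-tilting and let $T_S$ be the sum over a set $S$ of vertices. For $i\notin S$, complete a minimal right $\operatorname{add}T_S$-approximation to a triangle
$$T_i'\longrightarrow\bigoplus_{j\in S}T_j^{\,c^S_{ji}}\longrightarrow T_i\longrightarrow\Sigma T_i'.\tag{3.2.1}$$
Then $T_S\oplus\bigoplus T_i'$ is basic cluster-tilting [IY, section 5].

The number $c^S_{ji}$ is the dimension of $\operatorname{Hom}(T_j,T_i)$ modulo the morphisms factoring through a radical morphism from $T_j$ to $\operatorname{add}T_S$. Hence $c^S_{ji}\ge\dim M_i$ for each representation $M$ of $\operatorname{End}(T)$ which is generated by a vector at $j$ and has total dimension one on $S$.

### 3.3. Reminders on contractions

**Theorem 3.3.1** ([V, sections 3.4 and 3.5]). *Let $R$ be a complete local noetherian $\mathbb C$-algebra with residue field $\mathbb C$. Let $Z\to\operatorname{Spec}R$ be projective, with fibres of dimension at most one and $\mathrm R\Gamma(\mathcal O_Z)=R$.*

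- a) *The reduced irreducible curves $C_i$ in the closed fibre are projective lines, and line bundles on $Z$ are determined by their degrees on them.*
- b) *There is a tilting bundle $\mathcal O\oplus\mathcal V$, where $\mathcal V=\bigoplus\mathcal V_i$ has a globally generated dual. The bundle $\mathcal V_i$ has degree $-\delta_{ij}$ on $C_j$, and its rank is the multiplicity of $C_i$ in the closed fibre.*
- c) *The tilting equivalence takes $\mathcal O_{C_i}(-1)$ to the one-dimensional simple module at $\mathcal V_i$.*

The contraction algebra is the quotient of $\operatorname{End}(\mathcal V)$ by the morphisms factoring through $\operatorname{add}\mathcal O$. Its modules of finite length correspond to the iterated extensions of the $\mathcal O_{C_i}(-1)$.

If $R$ is artinian, every coherent sheaf $G$ with $\mathrm R\Gamma(G)=0$ is such an extension. Indeed, $H^1(\mathcal V^\vee\otimes G)$ vanishes, so $G$ corresponds to a module over the contraction algebra.

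## 4. Extremal cluster-tilting objects

### 4.1. Small representations

When we perturb a polynomial potential, we allow linear terms. We measure a perturbation by the sum of the absolute values of the coefficients of its cyclic derivatives. A representation is *critical* for $W$ if it annihilates the $\partial_aW$, i.e. if it is a critical point of $\operatorname{tr}W$.

**Lemma 4.1.1.** *Let $W$ be a polynomial potential satisfying (3.1.1). There is a $\delta>0$ with the following property. Let $\rho$ be critical for a perturbation $W'$ of size less than $\delta$, and let all arrows act with norm less than $\delta$. Then $\rho(\mathbb CQ)$ is spanned by the paths of length less than $N$. If $W'=W$, then $\rho(\mathfrak m^N)=0$.*

*Proof.* Write each path of length $N$ as a finite sum $\sum\alpha(\partial_aW)\beta+r$ with $r\in\mathfrak m^{N+1}$. Let $c\ge1$ bound the sums of the absolute values of the coefficients in these expressions. Put $\eta=1/4c$ and $\delta=\eta^{N+1}$.

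Give $\rho(\mathbb CQ)$ the quotient seminorm modulo the span of the short paths. Let $M$ be the supremum of $\eta^{-|p|}\|\rho(p)\|$ over all paths $p$. It is finite. If $|p|\ge N$, we rewrite the first $N$ arrows of $p$ and replace $\partial_aW$ with $\partial_a(W-W')$. This gives
$$\|\rho(p)\|\le(c\delta\eta^{-N}+c\eta)\,\eta^{|p|}M=\tfrac12\eta^{|p|}M.$$
Hence $M=0$. If $W'=W$, the same estimate applies to the operator norm and the paths of length at least $N$. ∎

### 4.2. Finiteness

For the rest of section 4, let $\mathcal C=\mathcal C_{Q,W}$, where $Q$ is connected and symmetric and $W$ is reduced and Jacobi-finite.

**Proposition 4.2.1.** *The category $\mathcal C$ has finitely many basic cluster-tilting objects.*

*Proof.* These objects correspond to the support $\tau$-tilting pairs of $J(W)$ and are determined by their $g$-vector cones [AIR]. For an integral $\theta$ in the relative interior of a facet of such a cone, there is a unique $\theta$-stable module $M$, and its dimension vector is normal to the facet [BST]. So it suffices to bound $D=\dim M$. We may assume that $W$ is polynomial.

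Let $\mathcal P$ be the space of linear combinations of cycles of length at most $L$, where $L\gg0$. We claim that for a general $W'\in\mathcal P$, each critical representation of dimension at most $D$ is semisimple.

Let $S$ and $S'$ be simple critical representations. Their critical extensions form the kernel of the Hessian pairing between $\operatorname{Ext}^1_Q(S,S')$ and $\operatorname{Ext}^1_Q(S',S)$. These spaces have the same dimension because $Q$ is symmetric.

Let $\mathfrak a$ be the annihilator of $S\oplus S'$. The algebra $\mathbb CQ/\mathfrak a^3$ has bounded dimension. It is Morita equivalent to the path algebra of the Ext-quiver of these simples, truncated at length three. So the gradients at $S$ and $S'$ and the Hessian pairing can be prescribed independently, the pairing being symmetric if $S=S'$. Therefore the variety of critical triples $(W',S,S')$ has dimension $\dim\mathcal P$, and the locus where the pairing degenerates has smaller dimension. This proves the claim.

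Being nilpotent, $M$ is isomorphic to a small representation. By Lemma 4.1.1, the nearby critical representations for $W$ are $J(W)$-modules. Thus $M$ is an isolated critical point of $\operatorname{tr}W$ on the smooth moduli space of $\theta$-stable representations of $Q$. Such a point persists under small perturbations. For a small general $W'$, we obtain a small critical representation of dimension $D$ which is stable and semisimple, hence simple. Now Lemma 4.1.1 bounds $D^2$. ∎

### 4.3. The extremal object

Choose an injective homomorphism $\ell\colon K_0(\mathcal C)\to\mathbb R$. Number the summands of each basic cluster-tilting object so that the $\ell_i=\ell(T_i)$ decrease. Let $T$ be such that $(\ell_1,\dots,\ell_n)$ is lexicographically maximal. By section 3.2, we may assume that $T$ is the canonical cluster-tilting object of $\mathcal C_{Q,W}$. The new quiver $Q$ is again symmetric, and it is connected because $\mathcal C$ is indecomposable.

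Apply (3.2.1) to $S=\{1,\dots,i-1\}$. By maximality,
$$\sum_{j<i}c^S_{ji}\ell_j=\ell_i+\ell(T_i')\le2\ell_i.$$
By induction, all $\ell_i$ are positive. It follows that
$$\sum_{j<i}c^S_{ji}\le1.\tag{4.3.1}$$
So $Q$ is obtained from the double of a tree by adding loops, and each vertex $i>1$ has exactly one smaller neighbour. We call the vertex 1 the *centre*.

The *letters* at a vertex $i$ are the loops at $i$ and the 2-cycles $\mu_j$ through its neighbours $j$. The terms of $W$ which are products of two such letters define a symmetric bilinear form $\langle\,,\rangle$ on their span. It vanishes on the span of the loops.

**Lemma 4.3.1.** *Let $j\in S$ be a neighbour of $i\notin S$. Let $\xi\neq0$ be a combination of the loops at $i$ and the $\mu_k$ with $k\notin S$. If $\xi$ is orthogonal to $\mu_j$ and to all loops at $i$, then $c^S_{ji}\ge2$.*

*Proof.* Take basis vectors $e$ at $j$, $v_0$ and $v_1$ at $i$, and $w_k$ at each $k$ with $\xi_{\mu_k}\ne0$. Let the arrows act by $e\mapsto v_0$ and $v_0\mapsto w_k\mapsto\xi_{\mu_k}v_1$. Let each loop $y$ at $i$ act by $v_0\mapsto\xi_yv_1$. All other actions are zero. The only Jacobian relations which do not hold trivially are $\langle\mu_j,\xi\rangle=0$ and $\langle y,\xi\rangle=0$. ∎

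**Proposition 4.3.2.**

- a) *The tree is a star with centre 1, and each other vertex has at most one loop. At such a vertex, let $\mu$ be the 2-cycle towards the centre and $\mu'$ the other one, if it exists. If there is a loop, it pairs non-trivially with $\mu$ and with $\mu'$. Otherwise, $\mu$ pairs non-trivially with $\mu'$.*
- b) *Let the $j$-th arm of the star have $m_j-1$ vertices. Let $S$ be a union of arms, and let $c_j$ be the multiplicity of the first vertex of the $j$-th arm in (3.2.1) for $i=1$. Then*
$$\sum_jc_j\Big(1-\frac1{m_j}\Big)<2.\tag{4.3.2}$$

*Proof.* a) By (4.3.1), the linear system of Lemma 4.3.1 has no non-zero solution for $S=\{1,\dots,i-1\}$. Solutions supported on the loops show that there is at most one loop and that it pairs non-trivially with $\mu$. Counting equations shows that there is at most one larger neighbour. If there is one, the determinant of the system gives the remaining assertions.

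b) Mutation at single vertices shows that $\ell$ is concave along each arm, with value zero beyond the tip. So its value at the first vertex of the $j$-th arm is at least $(1-1/m_j)\ell_1$. On the other hand, $[T_1']\ne[T_1]$, so that $\ell_1+\ell(T_1')<2\ell_1$. ∎

### 4.4. Star potentials

Let $x=z_0$ be a loop at a vertex $0$, and let $V_1,\dots,V_m\in z^2\mathbb C[[z]]$. Add vertices $1,\dots,m-1$ with loops $z_i$ and arrows $a_i\colon i\to i-1$ and $b_i\colon i-1\to i$. The *arm* with *branches* $V_i$ is
$$A(x)=V_1(x)+\sum_{i=1}^{m-1}\big(z_{i-1}a_ib_i-z_ib_ia_i+(V_{i+1}-V_i)(z_i)\big).$$
It is *pure* if $m=1$. The *order* $o_i\in[1,\infty]$ of a branch is the order of the derivative $V_i'$. The *degree* of the arm is $p=\sum o_i$, and we put $p(q)=\sum\min(o_i,q)$.

A *star potential* is a sum
$$W=\sum_{j=1}^dA_j(x_j)+g(x_1,\dots,x_d),$$
where the $x_j$ are loops at the same vertex. A series in $x_j$ alone may be removed from $g$ and added to all branches of $A_j$. We may also rescale $x_j$ without changing the orders, by rescaling the $z_i$ and $a_i$.

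**Proposition 4.4.1.** *The algebra $\operatorname{End}(T)$ is the Jacobian algebra of a star potential whose non-pure arms are the arms of the tree. We can arrange that $g$ has order at least 3, or that $d=2$, or that $d=3$ and all of $x_1x_2$, $x_1x_3$, $x_2x_3$ occur in $g$.*

*Proof.* Give loops weight 2 and the other arrows weight 1. Then $W$ has weight $\ge4$. We first normalise $W_4$ along each arm, starting at the tip.

At the tip, we substitute $z+c\mu$ for the loop $z$, if there is one. Otherwise, we add a new loop $z$ and the term $-(z-2c\mu)^2/4c$. This changes the coefficient of $\mu^2$ by an arbitrary non-zero constant.

At the next vertex, consider the terms $\gamma\mu\mu'+c\mu'^2$. If there is a loop $z$, a substitution $z\mapsto z+\lambda\mu+\lambda'\mu'$ removes them. Otherwise, provided that $c\ne0$, we remove them by adding $-(z-2c\mu'-\gamma\mu)^2/4c$ with a new loop $z$. By Proposition 4.3.2, the coefficient of $\mu^2$ changes by a non-constant Möbius function of $c$.

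So for a general choice at the tip, we can continue up to the centre. After rescaling, the terms of weight 4 containing the $z_i$, $i\ge1$, are those of an arm. What remains of $W_4$ is a quadratic form $\Theta(y,\mu_1,\dots,\mu_k)$ in the letters at the centre. Its coefficients of the $\mu_j^2$ may be taken general, and its other coefficients are unchanged.

Add loops $x_j,t_j$ and the terms $x_j(\mu_j-t_j)$. After a shift of the $x_j$, we may replace $\Theta(y,\mu)$ with $\Theta(y,t)$.

The cyclic derivatives of the new $W_4$ allow us to replace $a_iz_i$ with $z_{i-1}a_i$. They also express $a_ib_i$ through paths avoiding the vertex $i$. So modulo these derivatives, each cycle is a combination of powers of the $z_i$ and words in the loops at the centre. By substitutions of increasing weight, all terms of higher weight take this form. We now have a star potential.

Since the diagonal coefficients are general, the radical of $\Theta$ consists of the combinations of loops orthogonal to all $\mu_j$. Let $r$ be its dimension. Eliminating a complement containing the $t_j$ leaves $d=k+r$ loops. The quadratic part of $g$ involves only $x_1,\dots,x_k$, and is given up to sign by the inverse of $\Theta$ on this complement.

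If $k\le1$, we move this quadratic part into the arm. By (4.3.2), we have $k\le3$. If $k=2$, then (4.3.2) and Lemma 4.3.1 give $r=0$.

Let $k=3$. With $S$ the union of all arms, we find that the centre has at most one loop, and that this loop pairs non-trivially with all $\mu_j$. If there is no loop, the unions of two arms show that each $\mu_j$ pairs non-trivially with another one. In both cases, $r=0$ and the off-diagonal cofactors of $\Theta$ indexed by the $\mu_j$ are non-zero for a general diagonal. ∎

## 5. On the virtues of star potentials

### 5.1. Flows

Let $x$ be one of the central loops of a star potential. Put $\tau=-\partial_xg$ and $f_i(z,\tau)=\tau-V_i'(z)$. Put $\tau_0=\tau$ and $\tau_i=b_ia_i+V_i'(z_i)$. The Jacobian relations for $x$ and the arrows of its arm are equivalent to the following conditions: $z_i$ commutes with $\tau_i$, the $a_i$ and $b_i$ intertwine these pairs, and
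$$a_ib_i=f_i(z_{i-1},\tau_{i-1}),\qquad b_ia_i=f_i(z_i,\tau_i),\qquad f_m(z_{m-1},\tau_{m-1})=0.\tag{5.1.1}$$
Therefore, in $J(W)$, we have
$$[x,\tau]=0\quad\text{and}\quad P(x,\tau):=f_1(x,\tau)\cdots f_m(x,\tau)=0.\tag{5.1.2}$$
Conversely, operators satisfying (5.1.2) extend to the arm. At the vertex $i$, take the image of $f_1\cdots f_i$. Let $a_i$ be the inclusion and $b_i=f_i$.

For a polynomial $H(z,\tau)$, put $H_i(z)=H(z,V_i'(z))$. Since $f_i$ divides $H-H_i$, the values of $H-H_i$ at the vertices $i-1$ and $i$ agree in $\operatorname{Tr}J(W)$. Summing over $i$ gives
$$H(x,\tau)\equiv H_1(x)+\sum_{i=1}^{m-1}(H_{i+1}-H_i)(z_i).\tag{5.1.3}$$
The right-hand side is the variation of the arm when each $V_i$ varies by $H_i$.

**Lemma 5.1.1.** *Let $W$ be a Jacobi-finite star potential. Give the $x_j$ positive integer weights and let $g$ have weight $\ge w$.*

- a) *Suppose that all branches of $A_j$ satisfy $(o_i+1)\operatorname{wt}x_j<w$. Let $hx_j^{p_j}$ be homogeneous of weight $n\ge w$. Then a right equivalence adds to $g$ this element and terms of weight $>n$, without changing the arms.*
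- b) *Put $\tau_j^0=-\partial_{x_j}g_w$. Let $B$ be the quotient of $\mathbb C\langle x_1,\dots,x_d\rangle$ by the $[x_j,\tau_j^0]$ and the $P_j^0(x_j,\tau_j^0)$. Here $P_j^0$ is the initial form of $P_j$ when $\tau$ has weight $w-\operatorname{wt}x_j$. Let $\mathcal S$ be a graded space of potentials. Suppose that in weights $>w$, the space $\operatorname{Tr}B$ is spanned by $\mathcal S$ and the $x_j^l(\tau_j^0)^k$ with $l\ge1$. Then, by modifying $g$ and the branches without changing $J(W)$, we can achieve $g\in g_w+\mathcal S$.*

*Proof.* Let $W_\sigma$ be a family with coefficients polynomial in $\sigma$. Suppose that $\dot W_\sigma\equiv\sum_a\xi_a\partial_aW_\sigma$, where the $\xi_a\in\mathfrak m$ also have polynomial coefficients. Integrating the derivation $a\mapsto-\xi_a$ in each $\mathbb CQ/\mathfrak m^r$ shows that $W_0$ and $W_1$ are right equivalent.

The derivations of (5.1.2) and (5.1.3) are valid over $\mathbb C[\sigma]$. So we may apply this remark to the solutions of
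$$\dot g=h[x,\tau],\qquad\dot g=hP(x,\tau),\qquad\big(\dot g=-cx^l\tau^k,\ \ \dot V_i=cz^l(V_i')^k\big).$$
The $\xi_a$ do lie in $\mathfrak m$. Indeed, in these derivations each cyclic derivative is multiplied by an element of $\mathfrak m$, except in the relation $P=0$ for a pure arm. In that case, $h$ has positive weight in both a) and b).

For a), use the second equation. The initial form of $P$ is a non-zero multiple of $x^p$, and all terms involving $\tau$ have higher weight. So each component of $g$ influences only components of higher weight. The equation therefore has a polynomial solution, which has the required effect.

For b), we proceed by induction on the weight $n>w$. The three equations are again triangular for the weight of $g$ and the degree of the $V_i$. The third one does not change $P^0$, because $l\ge1$ and $x^l\tau^k$ has weight $>w$. So we can move $g_n$ into $\mathcal S$ without changing $B$ or the lower components of $g$. By determinacy, finitely many steps suffice. ∎

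### 5.2. Computations of traces

**Lemma 5.2.1.**

- a) *If $\sum1/p_j>1$, the space $\operatorname{Tr}\big(\mathbb C\langle x_1,x_2,x_3\rangle/(\sum x_j,\ x_j^{p_j})\big)$ is spanned by the powers of the $x_j$.*
- b) *For the algebras $\mathbb C\langle x,y\rangle/(y^4,K^5)$ and $\mathbb C\langle x,y\rangle/(y^2,K^7)$, the space $\operatorname{Tr}$ is spanned by the $y^j$ and the $\operatorname{tr}K^j$.*
- c) *For $\mathbb C\langle x,y\rangle/(y^3,[x^2,y],(xy+yx)^2)$, it is spanned by the $x^n$, $x^ny$, $x^{2n}y^2$ and by $xy^2$.*

*Proof.* We use the following remark repeatedly. Suppose that $x^2=0$. If a relation is followed cyclically by the letter $x$, its terms ending in $x$ may be dropped.

a) The assertion is clear if some $p_j$ equals 1. Otherwise, write $x=x_1$, $y=x_2$ and $z=x+y$. For $(2,2,p)$, the mixed cyclic words are the $(xy)^i\equiv z^{2i}/2$. The remaining algebras are quotients of the one for $(2,3,5)$.

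There, the mixed cyclic words are words in $u=xy$ and $v=xy^2$, and
$$z^5=y^2xy^2+xyxy^2+xy^2xy+yxyxy+yxy^2x+y^2xyx+xyxyx.$$
Inside such words, the relations $xz^5y^j$ for $j=0,1,2$ give
$$v^2=-u^3,\qquad u^2v+uvu+vu^2=0,\qquad vuv=-uv^2=u^4.$$
So $u^3$ is central and $vu^2v=0$. Hence $vu^mv$ equals $-u^{m+3}$, $u^{m+3}$ or $0$ according as $m$ is $0$, $1$ or $2$ modulo 3.

Since $vu^mv\equiv-u^{m+3}$, we get $u^{m+3}\equiv0$ if $3\nmid m$. If $3\mid m$ and $m>0$, then $u^{m+3}=vuvu^{m-1}\equiv uvu^{m-1}v=0$. Moreover, $u^mv\equiv0$ for $m\ge2$. The remaining words are given by
$$z^2\equiv2u+y^2,\quad z^3\equiv3v,\quad z^4\equiv2u^2,\quad z^5\equiv5uv,\quad z^6\equiv2u^3+3v^2\equiv-u^3.$$

For b) and c), we first prove a claim. Let $e\ge1$, and suppose that
$$y^{e+2}=0,\qquad xy^ix=0\ \ (0\le i<e),\qquad r_e:=xy^{e+1}x+xy^exy+yxy^ex=0.$$
Then each cyclic word containing $x$ at least twice vanishes.

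Indeed, such a word is a word in $u=xy^e$ and $v=xy^{e+1}$. The relations $r_ey^j$ give $2u^2\equiv3uv\equiv v^2\equiv0$. The relations $xy^ir_ey^j$ give
$$u^3=u^2v=uvu=vu^2=v^3=0\quad\text{and}\quad uv^2=-vuv.$$
The monomial relations leave only the powers of $uv^2$, and the last relation kills these. This proves the claim.

c) The claim with $e=1$ applies modulo the central element $x^2$. It remains to note that $4x^{2n+1}y^2\equiv x^{2n-1}(xy+yx)^2=0$ for $n\ge1$.

b) In the first algebra, $h_4=xh_3=0$ gives
$$x^2=-xy^2-yxy-y^2x\quad\text{and}\quad xyx=yxy^2+y^2xy.$$
Computing $x^2yx$ in two ways shows that $r_2$ vanishes modulo words with fewer letters $x$. By the claim, $\operatorname{Tr}$ is spanned by the $y^j$ and the $xy^j$. The relations $xh_3\equiv2x^2y+xy^3$ and $h_4y\equiv x^2y+3xy^3$ give $xy^3\equiv0$. Finally,
$$\operatorname{tr}K^2\equiv y^2+2x,\qquad\operatorname{tr}K^3\equiv y^3+3xy,\qquad\operatorname{tr}K^4\equiv-2xy^2.$$

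In the second algebra, we have $h_5=x^2y+xyx+yx^2$ and $xh_5=0$. We also have $x^3=-r$, where $r=xyxy+yxyx+yx^2y$. Put $u=yx$ and $v=yx^2$, and work modulo words with fewer letters $x$.

The relations $yxh_5$ and $yxh_5x$ give $uv=-vu$ and $v^2=0$. Since $rh_5=0$, the relation $yrh_5$ gives $u^4=0$, and $5u^2v\equiv rh_5=0$. Furthermore, $u^3\equiv ru\equiv-x^4y\equiv-x^2h_5/3=0$. This leaves $1$ and $y,x,u,x^2,v,u^2$. The latter are non-zero multiples of $\operatorname{tr}K,\dots,\operatorname{tr}K^6$. ∎

### 5.3. A criterion for infinite dimension

Let $Q^\circ$ be a quiver whose arrows have integer weights in $[0,w-1]$. Let $X_1,\dots,X_k$ be distinct loops carrying arms $A_j$. We also allow $X_j$ to be a $2\times2$ matrix formed by four further arrows of equal weight on two vertices, with the pure arm $\operatorname{tr}V(X_j)$. We assume that at most one arrow has weight zero, and that it is one of the $X_j$.

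For each branch, fix an integer $o_{ji}\ge1$ which is at most its order and satisfies $(o_{ji}+1)\operatorname{wt}X_j\le w$. The branch is *marginal* if equality holds.

A *test* consists of

- polynomials $\pi_j$ with simple roots, of degree at most $\sum_io_{ji}$;
- a finite combination $g^\circ$ of cycles of $Q^\circ$ of weight at most $w$;
- a simple representation $\rho$ of $Q^\circ$ with $\pi_j(X_j)=0$, which is a non-degenerate critical point of $\operatorname{tr}g^\circ$ on the manifold of isomorphism classes of such representations.

We allow this manifold to be cut down by $\operatorname{tr}t=0$, for one loop $t$ not involved in the $X_j$.

**Proposition 5.3.1.** *If there are tests of arbitrarily large dimension, then $W=\sum A_j+g$ is Jacobi-infinite for each potential $g$ on $Q^\circ$ of weight $\ge w$.*

*Proof.* Suppose that $W$ satisfies (3.1.1). Choose a test for which $(\dim\rho)^2$ exceeds the number of paths of length less than $N$. Fix $L\gg0$. Consider the polynomial potentials of degree at most $L$ of the same shape as $W$, with branches of orders at least $o_{ji}$. A general one satisfies (3.1.1) with the same $N$. We will contradict Lemma 4.1.1 for such a potential.

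Let $\mathcal R$ be the variety of isomorphism classes of simple representations of $Q^\circ$, together with a distribution of the distinct eigenvalues of each $X_j$ among the branches of $A_j$. It is étale over the moduli space of simple representations. Let $X_{ji}$ be the restriction of $X_j$ to the sum of the generalised eigenspaces assigned to the $i$-th branch, and put
$$F_W=\operatorname{tr}g+\sum\operatorname{tr}V_{ji}(X_{ji}).$$
A critical point of $F_W$ satisfies (5.1.2), so it extends to a critical representation for $W$. After adding unused roots, write $\pi_j=\prod_i\pi_{ji}$, where $\pi_{ji}$ is monic of degree $o_{ji}$. Then $\rho$ is a point of the submanifold of $\mathcal R$ defined by the constraints $\pi_{ji}(X_{ji})=0$.

*Step 1: releasing constraints.* We can remove any set of these constraints if we add terms $c_{ji}\operatorname{tr}U_{ji}(X_{ji})$ to the function. Here the $|c_{ji}|$ are large, and $U_{ji}'$ is the product of $\pi_{ji}$ and a function which does not vanish at its roots.

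To see this, take as normal coordinates the blocks $\eta_\zeta$ of $X_j-\zeta$ belonging to the eigenvalues near each root $\zeta$. Divide the corresponding critical equations by $c_{ji}$. For $c_{ji}^{-1}=0$, they read $U_{ji}'(\zeta+\eta_\zeta)=0$, and the whole system has an invertible triangular Jacobian. The implicit function theorem gives a non-degenerate critical point near $\rho$. It also allows small changes of $g^\circ$ and the $U_{ji}$.

*Step 2: general parameters.* Release the marginal branches, with $U_{ji}'=\pi_{ji}$. Consider the parameters consisting of $g^\circ$, all the $\pi_{ji}$ and the marginal $c_{ji}$. Those admitting a non-degenerate critical point form a constructible set with non-empty interior. So they contain a Zariski dense open set.

We may therefore fix a general $W$, and require that $g^\circ_w=g_w$ and that the marginal $c_{ji}$ be the leading coefficients of the $V_{ji}'$. We can then still choose the roots of the $\pi_{ji}$ arbitrarily small.

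*Step 3: scaling.* Write $V_{ji}'=z^{o_{ji}}\upsilon_{ji}(z)$ and $a_j=\operatorname{wt}X_j$. Define $W_\varepsilon$ by
$$g_\varepsilon=g+\sum_{n<w}\varepsilon^{w-n}g^\circ_n,\qquad V_{ji,\varepsilon}'(z)=\varepsilon^{a_jo_{ji}}\,\pi_{ji}(\varepsilon^{-a_j}z)\,\upsilon_{ji}(z).$$
Let $\varepsilon$ act on representations through the weights. Then
$$\varepsilon^{-w}F_{W_\varepsilon}(\varepsilon\cdot\rho)=\operatorname{tr}g^\circ+O(\varepsilon)+\sum\varepsilon^{a_j(o_{ji}+1)-w}\operatorname{tr}U_{ji,\varepsilon}(X_{ji}),$$
where $U_{ji,\varepsilon}'=\pi_{ji}(z)\upsilon_{ji}(\varepsilon^{a_j}z)$. By Step 1, applied to the remaining branches, this function has critical points $\rho_\varepsilon$ which converge as $\varepsilon\to0$. If we have imposed $\operatorname{tr}t=0$, we add to $W_\varepsilon$ a multiple of $t$ of size $O(\varepsilon)$, so that they become critical without this constraint.

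A loop of weight zero converges to a diagonalisable matrix with small eigenvalues. So in a suitable basis, $\varepsilon\cdot\rho_\varepsilon$ is small. After rescaling the arrows of the arms, its extension to the arms is small as well. Moreover, $W_\varepsilon$ is close to $W$. The image of the path algebra has dimension at least $(\dim\rho)^2$, which contradicts Lemma 4.1.1. ∎

### 5.4. Construction of tests

**Corollary 5.4.1.** *The following potentials are Jacobi-infinite.*

- a) *$\sum A_j(x_j)+g(x,t)$, where the $x_j$ have weight 1, the loop $t$ has weight $q\ge1$, the potential $g$ has weight $\ge q+1$, and $\sum(1-1/p_j(q))\ge2$.*

*In the remaining cases, $W=A_1(x)+A_2(y)+g(x,y)$.*

- b) *$(p_1,p_2)=(2,3)$, and either all words of $g$ contain $x$ at least three times, or all contain $y$ at least four times.*
- c) *$p_1(2)\ge4$, $p_2=2$, and all words of $g$ contain $x$ at least three times.*
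- d) *$A_1=0$, $p_2\ge5$, and $g$ has weight $\ge6$ for the weights $(2,1)$.*
- e) *$A_1$ has two branches, with $o_1=1$ and $o_2\ge2$; moreover $p_2\ge5$, and $g-\operatorname{tr}K^5/5$ has weight $\ge6$ for the weights $(2,1)$.*

*Proof.* Consider an extended Dynkin star of type $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Let $\gamma=n\delta+\alpha$, where $\delta$ is the null root and $\alpha$ the central simple root. For a very general $\lambda$ orthogonal to $\gamma$, the deformed preprojective algebra $\Pi^\lambda$ has a unique finite-dimensional simple module. It has dimension vector $\gamma$ and no self-extensions [CB1].

By the dictionary of [CB2], we obtain polynomials $\pi_j$ of the given degrees, with simple roots, having the following property. All finite-dimensional modules over
$$\Lambda=\mathbb C\langle x_1,\dots,x_k\rangle\big/\big(\textstyle\sum x_j,\ \pi_j(x_j)\big)$$
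are sums of copies of one simple module, whose dimension grows with $n$. The roots are very general subject to the trace condition.

In each test below, we check non-degeneracy by showing that a critical deformation over the dual numbers $\mathbb C[\epsilon]$ is trivial. Notice that all endomorphisms of such a deformation are scalars.

a) The tuple $(p_j(q))$ dominates one of the four types. Superfluous $x_j$ act by zero. Take $g^\circ=-t\sum x_j$ at $t=0$ and impose $\operatorname{tr}t=0$. In a critical deformation, $t$ commutes with the $x_j$, so it vanishes. The sum $\sum x_j$ is a scalar of trace zero. So the deformation is a $\Lambda$-module and is trivial.

b), c) Use the degrees $(2,3,6)$, respectively $(4,2,4)$. Take $g^\circ=V(-x-y)$, where $V'=\pi_3$. In a critical deformation, $V'(-x-y)$ is a scalar $c\epsilon$. Since $\operatorname{tr}(x+y)$ is constant, we have
$$c\sum n_i/\pi_3'(\zeta_i)=0,$$
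where $n_i$ is the multiplicity of the eigenvalue $\zeta_i$. The $n_i$ are not all equal, so this sum is a non-zero rational function of the $\zeta_i$. Hence $c=0$.

Reduce $g^\circ$ modulo $\pi_1(x)$ and $\pi_2(y)$. In case b), its cyclic words then contain $x$ at most three times and $y$ at most four times. In case c), they contain $x$ at most three times. Now use the weights $(1,0)$ with $w=3$, or $(0,1)$ with $w=4$.

For d) and e), we reformulate the type $(2,3,6)$. After translations, $\pi_1$ has the roots $0$ and $\kappa$, we have $\pi_3(0)=0$, and $\pi_2(0)\pi_2(-\kappa)\ne0$. To a $\Lambda$-module, attach the endomorphism
$$(e,e')\mapsto\big(x_3(e+e'),\,x_1(e+e')\big)\quad\text{of}\quad\operatorname{im}x_3\oplus\operatorname{im}x_1.$$
The module is recovered as the image of this endomorphism. Subtracting $\kappa$, we identify $\Lambda$-modules with the triples $(y,a,b)$ satisfying
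$$\pi(K')=0\ \text{ and }\ \tilde\pi(y)=0,\qquad\text{where } K'=\begin{pmatrix}y&a\\b&0\end{pmatrix}.\tag{5.4.1}$$
Here $\pi(z)=(z+\kappa)\pi_2(-z-\kappa)$ has degree 4 and $\tilde\pi(z)=\pi_3(z+\kappa)/(z+\kappa)$ has degree 5.

Since $K'$ is invertible, $a$ is injective and $b$ is surjective. Putting $x=ab$ identifies these triples with the pairs $(x,y)$ satisfying $K\pi(K)=0$ and $\tilde\pi(y)=0$. Indeed, $K'$ is the map induced by $K$ modulo its kernel.

d) Replace $g(x,y)$ with $g(x,y')-t(y'-y)$, where $y'$ has weight 1 and $t$ has weight 5. Take
$$g^\circ=\operatorname{tr}V(K(x,y'))-t(y'-y),\qquad V'=z\pi(z),$$
and impose $\operatorname{tr}t=0$. The critical equations say that $V'(K)=t\cdot1$, that $[t,y]=0$ and that $y'-y$ is a scalar. So $t=0$. Then $\operatorname{tr}K$ is constant, so that $y'=y$. This is a test for $w=6$.

e) Eliminate $x$ and the loop $z_1$ of the first arm. The terms in $(ab)^2$ cancel, and after rescaling we obtain $\operatorname{tr}K'^5/5+A_2(y)$ plus terms of weight $\ge6$. Introduce loops $y',y''$ of weight 1 and $t,t'$ of weight 5. Replace $\operatorname{tr}K'^5/5$ with
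$$\tfrac15\operatorname{tr}X^5+g^\circ,\qquad X=\begin{pmatrix}y'&a\\b&y''\end{pmatrix},\qquad g^\circ=-t(y'-y)-t'y''.$$
Use the polynomial $\pi$ for $X$ and $\tilde\pi$ for $y$, and impose $\operatorname{tr}t=0$. In a critical deformation, $(t,t')$ is an endomorphism and so vanishes. As before, $y''=0$ and $y'=y$. So (5.4.1) gives tests for $w=6$. ∎

## 6. The normal form theorem

### 6.1. The statement

**Theorem 6.1.1.** *Let $T$ be the cluster-tilting object of section 4.3. Then $\operatorname{End}(T)$ is the Jacobian algebra of a polynomial potential of one of the following types.*

- I) *$A_1(x_1)+A_2(x_2)+A_3(x_3)-t(x_1+x_2+x_3)+U(t)$.*
- II) *$A_1(x)+A_2(y)+g(x,y)$, where $g$ is symmetrised.*

### 6.2. Two lemmas

In this section, $W=A_1(x)+A_2(y)+g(x,y)$ is a potential for $\operatorname{End}(T)$, and we use the weights $(2,1)$.

**Lemma 6.2.1.** *In each of the following cases, $J(W)$ is given by a potential of type II. The dots stand for terms of higher weight.*

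- a) *$g=\operatorname{tr}K^6/6+\cdots$, $A_1=0$ and $p_2\le4$.*
- b) *$g=\operatorname{tr}K^w/w+\cdots$, and $A_1$ has two branches, one of order 1 and the other of order at least $(w-1)/2$. Here $w=5$ and $p_2\le4$, or $w=7$ and $p_2=2$.*
- c) *$g=x^2y+\cdots$, $A_1$ has two branches of orders at least 2, and $p_2=3$.*

*Proof.* We apply part b) of Lemma 5.1.1, with $\mathcal S$ the space of symmetrised potentials. In case c), the algebra $B$ is that of part c) of Lemma 5.2.1, and $x^{2n}y^2\equiv\pm y^2(\tau_2^0)^n$.

In cases a) and b), we have $\tau_1^0=-h_{w-2}$. Put $t=-\tau_2^0=h_{w-1}$. In $B$, we have $xh_{w-2}=h_{w-2}x=0$. The two recursions for $h_w$ and $h_{w+1}$ then show that $t$ is central and that $K^w=tK$. In case a), we even have $K^5=t$.

So $B/(t)$ is a quotient of an algebra in part b) of Lemma 5.2.1. Hence $\operatorname{Tr}B$ is spanned by the $y^jt^k$ with $j\ge1$ and by the symmetrised elements
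$$t^k=h_{k(w-1)}\quad\text{and}\quad t^k\operatorname{tr}K^j=\operatorname{tr}K^{j+k(w-1)},\quad j\ge1.\qquad∎$$

**Lemma 6.2.2.** *Suppose that $A_1$ is not pure, that each word of $g$ contains both letters, and that $xy$ and $xy^2$ do not occur in $g$.*

- a) *If $p_2\ge3$, then $A_1$ has exactly two branches.*
- b) *If $p_2\ge4$, then $xy^3$ occurs in $g$.*
- c) *If $p_2\ge4$ and $x^2y$ occurs in $g$, then the first branch of $A_1$ has order 1.*

*Proof.* Let $y$ be a nilpotent Jordan block of size $c\le p_2$, with $yv_i=v_{i+1}$. Suppose that $x$ is a nilpotent operator with
$$xv_0=0,\qquad V_1'(x)+\partial_xg=0,\qquad\partial_yg=0,$$
where $V_1$ is the first branch of $A_1$. Extend this representation to the second arm as in section 5.1. At the first vertex of the first arm, put a line which $a_1$ maps onto $\mathbb Cv_0$, and let $b_1=z_1=0$. Taking $S$ to be the first arm, we get $c_1\ge c$. By (4.3.2), we have $c\le3$, and $c\le2$ if $A_1$ has at least three branches.

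If a) fails, take $x=0$ and $c=3$. If b) fails, take $x=0$ and $c=4$. Suppose that c) fails, and let $g_5=\alpha x^2y+\beta xy^3$. Take $c=4$, put $xv_1=-(\beta/\alpha)v_3$, and let $x$ kill the other basis vectors. Then all words of weight at least 4 act by zero, and the equations hold. ∎

### 6.3. Proof of Theorem 6.1.1

For $q\ge1$, consider the following statement.

> $H(q)$: $\operatorname{End}(T)$ is the Jacobian algebra of $\sum_{j=1}^3A_j(x_j)-t\sum x_j+U(t)+E(x,t)$, where $E$ has weight $>q+1$ for $\operatorname{wt}x_j=1$ and $\operatorname{wt}t=q$.

*The statement $H(1)$ holds.* We start from Proposition 4.4.1. Suppose that $d\ge3$ and that $g$ has order at least 3. As the proof of that proposition shows, the pure arms then have order at least 2, so all $p_j(2)$ are at least 2. Add loops $t$ and $x_{d+1}$, the latter with the zero arm, and the term $-t\sum_{j\le d+1}x_j$. This does not change the algebra and contradicts part a) of Corollary 5.4.1 for $q=2$.

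If $d\le1$, add loops $y$ with the arms $y^2$. If $d=2$, we may assume that $g_2$ is a multiple of $(x_1+x_2)^2$, and we take it as a third, pure arm. If $d=3$, we may assume that $g_2=-(\sum x_j)^2/4$, and we replace it with $t^2-t\sum x_j$.

*It suffices to prove $H(q)$ for large $q$.* By determinacy, we can then arrange that all branches have order at most $q$. Part a) of Corollary 5.4.1 gives $\sum1/p_j>1$. Apply part b) of Lemma 5.1.1, where $t$ carries the zero arm and $\mathcal S$ is spanned by the powers of $t$. In $B$, the element $t$ is central, and $B/(t)$ is the algebra in part a) of Lemma 5.2.1. So we obtain a potential of type I.

*The inductive step.* Let $q\ge2$ and assume $H(q-1)$. We show that $H(q)$ holds or that we reach type II.

Give $t$ the weight $q$. Then $E$ has weight $\ge q+1$, and $E_{q+1}$ does not involve $t$. By part a) of Corollary 5.4.1,
$$\sum1/p_j(q)>1.\tag{6.3.1}$$
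Call an arm *closed* if all its orders are less than $q$. Call it *free* if it is pure and not closed. A free arm has $p(q)=q$. An arm which is neither closed nor free has $p(q)>q$.

Up to terms of higher weight, we can modify $E_{q+1}$ in three ways:

- by multiples of $\sum x_j$, using a shift of $t$;
- by multiples of $x_j^{p_j}$ for the closed arms, using part a) of Lemma 5.1.1;
- by the powers $x_j^{q+1}$, which we move into the arms.

If no arm is free, then $H(q)$ follows from part a) of Lemma 5.2.1. If some arm has degree one, it is immediate. So assume that all $p_j(q)$ are at least 2 and that the third arm is free.

Eliminating $t$ and $x_3$ gives a potential $A_1(x)+A_2(y)+g(x,y)$, where $g$ has order at least $q+1$. By part a) of Lemma 5.1.1 and determinacy, we may assume that $g$ is *normalised*: each of its words contains both letters, and none contains $x_j^{p_j}$ for a closed arm.

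To obtain $H(q)$, it suffices to write $g_{q+1}$ as a multiple of $(\alpha x+\beta y)^{q+1}$ with $\alpha\beta\ne0$, modulo the words just excluded. We may change the variable of a free arm linearly before doing so.

**Three free arms.** By (6.3.1), we have $q=2$. Cyclic cubic forms in two letters are ordinary binary cubics. Each of these is a combination of the cubes of three pairwise independent linear forms. So $H(2)$ holds.

**Two free arms.** Let the arm of $x$ be the one which is not free. Then $q=2$, or $q=3$ and this arm is closed of degree 2. We need to write $g_{q+1}$ as a combination of two powers $(y+sx)^{q+1}$. If $q=p_1=2$, this is always possible.

Otherwise, modulo the excluded words, these powers are
$$y^3+3s\,xy^2+3s^2x^2y,\quad\text{respectively}\quad y^4+4s\,xy^3+2s^2xyxy.$$
They describe a conic with one point removed. So $H(q)$ holds unless $g_{q+1}$ is a non-zero multiple of $x^2y$, respectively $xyxy$, and $y^{q+1}$ does not occur in $A_2$. These exceptions are included in cases 1) and 2) below.

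**One free arm.** By (6.3.1), and up to exchanging $x$ and $y$, the normalised words of length $q+1$ are among

- $x^2y$ and $xy^2$, if $q=2$;
- $xyxy$ and $xy^3$, if $q=3$, where $p_1=2$;
- $xyxy^2$, if $q=4$;
- $(xy)^3$ and $(xy^2)^2$, if $q=5$, where $p_1=2$ and $p_2\le3$;
- the powers of $xy$, if $q\ge6$.

So $H(q)$ holds unless two normalised words are available and exactly one of them occurs.

We are left with four cases. In cases 1) to 3), we use the weights $(2,1)$ from now on.

**1)** *The cubic part of $g$ is a non-zero multiple of $x^2y$. The arm $A_1$ is not pure, $p_1(2)\ge3$ and $p_2\ge3$.*

By Lemma 6.2.2, the arm $A_1$ has two branches. At least one of them has order at least 2. The potential $g$ has weight $\ge5$.

If $p_2=3$, part a) of Lemma 5.1.1 lets us prescribe the coefficients of $xy^3$ and $y^5$. So part b) or c) of Lemma 6.2.1 applies.

If $p_2\ge4$, then by Lemma 6.2.2, the word $xy^3$ occurs and the first branch has order 1. After rescaling and moving a multiple of $y^5$, we have $g_5=\operatorname{tr}K^5/5$, and $p_2$ is still at least 4. By part e) of Corollary 5.4.1, it equals 4. So part b) of Lemma 6.2.1 applies.

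**2)** *The potential $g$ has order 4, and its quartic part is a non-zero multiple of $xyxy$. We have $p_1=2$ and $p_2\ge4$.*

By part b) of Lemma 6.2.2, the arm $A_1$ is pure. Move it into $g$, which then has weight $\ge6$. By part d) of Corollary 5.4.1, we have $p_2=4$. Now
$$\operatorname{tr}K^6\equiv2x^3+3xyxy+6x^2y^2+6xy^4+y^6.$$
We match the first two coefficients of $\operatorname{tr}K^6/6$ by rescaling, the third by a substitution $x\mapsto x+cy^2$, and the last two by part a) of Lemma 5.1.1. So part a) of Lemma 6.2.1 applies.

**3)** *The potential $g$ has order 4 and, after exchanging $x$ and $y$, its quartic part is a non-zero multiple of $x^3y$. The arm $A_1$ is not pure, $p_1(3)\ge4$ and $p_2=2$.*

All words of $g$ contain $x$ at least three times. By part c) of Corollary 5.4.1, we have $p_1(2)\le3$. So $A_1$ has two branches, one of order 1 and one of order at least 3.

The potential $g$ has weight $\ge7$, and $\operatorname{tr}K^7\equiv7x^3y$ modulo $y^2$. By rescaling and part a) of Lemma 5.1.1, we arrive at part b) of Lemma 6.2.1.

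**4)** *We have $q=5$ and $(p_1,p_2)=(2,3)$, and only one of $(xy)^3$ and $(xy^2)^2$ occurs.*

All words of $g$ are words in $xy$ and $xy^2$ of length at least 6. So either all of them contain $x$ at least three times, or all contain $y$ at least four times. This contradicts part b) of Corollary 5.4.1.

In all cases, determinacy makes the resulting potential polynomial. This concludes the proof of Theorem 6.1.1.

## 7. Construction of the threefolds

### 7.1. Gluing

Let $W$ be a Jacobi-finite potential of type I or II. By determinacy, we may assume that the branches of each arm are distinct.

We first define a smooth threefold $X_0$, which is an $\mathbb A^2$-bundle over $\mathbb P^1$. It has one marked fibre for each arm, and fibre coordinates $(z,\tau)$ near each marked fibre.

In type I, let $X_0=\operatorname{Tot}\mathcal O(1)\times\mathbb A^1_t$. Choose pairwise independent vectors $e_1,e_2,e_3\in\mathbb C^2$ with sum zero. They give three points of $\mathbb P^1$ and trivialisations of $\mathcal O(1)$ at these points. Extend the latter to local fibre coordinates $z$, add $U'(t)$ to the third one, and put $\tau=t$.

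In type II, write $g$ as the constant term in $s$ of $H(s,x+sy)$, where $H\in z^2\mathbb C[s^{\pm1},z]$. Glue two copies of $\mathbb A^3$ by
$$s'=1/s,\qquad z'=z/s,\qquad\tau+\tau'/s=-\partial_zH(s,z).$$
Mark the fibres $s=0$ and $s'=0$.

In both cases, $X_0$ has a nowhere vanishing 3-form with simple poles along the marked fibres.

Let $E$ be a finite-dimensional vector space. We describe the $\mathcal O_{X_0}$-module structures on $E\otimes\mathcal O_{\mathbb P^1}(-1)$.

In type I, they are given by operators $x_j$ commuting with $t$ such that $\sum x_j=U'(t)$.

In type II, the coordinate $z$ acts by some $x+sy$. Then $-\tau$ and $-\tau'/s$ act by the non-negative and the negative part of the Laurent polynomial $\partial_zH(s,x+sy)$. The commutator $[z,\tau]=-[z,\tau'/s]$ is polynomial in both $s$ and $1/s$. So it is constant and equals $-[x,\partial_xg]$.

In both cases, the pair $(z,\tau)$ acts on the $j$-th marked fibre by $(x_j,-\partial_{x_j}g)$. The only conditions are that these two operators commute and, in type I, that $\partial_tW=0$.

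Let $s$ be a local coordinate at a marked point, and let $f_i=\tau-V_i'(z)$ come from the corresponding arm. Near the marked fibre, replace $X_0$ with the hypersurface
$$sv=f_1\cdots f_m.$$
This gives a threefold $\bar X$. Let $\varpi\colon X\to\bar X$ be its standard small resolution. It has the smooth charts $u_iv_i=f_i$, where $u_1=s$ and $u_{i+1}=1/v_i$.

Then $X$ is smooth and quasi-projective, with trivial canonical bundle. It contains the strict transform $C_0$ of the zero section and, for each arm, a chain of $m-1$ projective lines. So we have a tree $C$ of smooth rational curves $C_i$ indexed by the vertices of the quiver.

### 7.2. The deformation algebra

Let $\mathcal N\subseteq\operatorname{coh}X$ be the category of iterated extensions of the $\mathcal O_{C_i}(-1)$.

**Proposition 7.2.1.** *The category $\mathcal N$ is equivalent to that of the finite-dimensional representations of $J(W)$.*

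*Proof.* We work near a marked fibre. Let $G_i$ be the divisor $u_i=0$, and put $L_i=\mathcal O(G_1+\dots+G_i)$. Then $L_m=\mathcal O(\operatorname{div}s)$, and $\bigoplus_{i=0}^{m-1}L_i$ is a tilting bundle relative to $\bar X$, cf. [V] and [IW, section 5].

A module over its endomorphism algebra is a cycle of $\mathbb C[z,\tau]$-modules $F_0,\dots,F_m=F_0$. It has maps $\alpha_i\colon F_i\to F_{i-1}$ and $\beta_i\colon F_{i-1}\to F_i$ whose two composites equal $f_i$, and $s$ acts by the cycle of the $\alpha_i$. A sheaf $F\in\mathcal N$ corresponds to the modules $F_i=\varpi_*(F\otimes L_i^{-1})$.

For a curve $C_i$ of the chain, the sheaf $\mathcal O_{C_i}(-1)$ corresponds to the simple module at $i$. For $\mathcal O_{C_0}(-1)$, we have $\alpha_1=s$, and the other $\alpha_i$ are invertible. It follows that for each $F\in\mathcal N$, we have $\varpi_*F\cong E_0\otimes\mathcal O(-1)$ over $\mathbb P^1$, and the maps $F_m\to F_i$ are injective. Their cokernels $E_i$ are finite-dimensional and satisfy (5.1.1). By section 7.1, they form a representation of $J(W)$.

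Conversely, given a representation, let $F_0=E_0\otimes\mathcal O(-1)$ with its $\mathcal O_{X_0}$-module structure. Put
$$F_i=\{(\phi,e)\in F_0\oplus E_i\mid\phi\bmod s=a_1\cdots a_ie\},$$
$$\alpha_i(\phi,e)=(\phi,a_ie),\qquad\beta_i(\phi,e)=(f_i\phi,b_ie).$$
Here $E_m=0$, so that $F_m=sF_0\cong F_0$. Both constructions are exact and match the simple objects. They are inverse to each other by the five lemma. ∎

### 7.3. Contractibility

**Proposition 7.3.1.** *There is a complete local isolated cDV singularity $R$ with a crepant resolution whose completion along the exceptional curve is the completion of $X$ along $C$.*

*Proof.* By Proposition 7.2.1, the category $\mathcal N$ has a basic projective generator $\mathcal E$, of length $\dim J(W)$. Since $\mathcal N$ is closed under extensions, $\operatorname{Ext}^1_X(\mathcal E,-)$ vanishes on $\mathcal N$.

*Step 1: we have $H^1(\mathcal O_Z)=0$ for each closed subscheme $Z$ supported on $C$.*

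Let $Z$ be a minimal counterexample. It is connected and has no embedded points. Its dualising sheaf $\omega_Z$ has non-zero sections, and by minimality each of them is an injection $\mathcal O_Z\to\omega_Z$. Hence $Z$ is generically Gorenstein, $H^0(\mathcal O_Z)=\mathbb C$, and $\chi(\mathcal O_Z)\le0\le\chi(\omega_Z)$.

Choose $\mathcal O_Z\subseteq G\subseteq\omega_Z$ with $\chi(G)=0$. Each proper pure quotient of $G$ contains some $\mathcal O_{Z'}$ with finite colength, where $Z'\ne Z$. So it has positive Euler characteristic. Thus $G$ is stable. It does not lie in $\mathcal N$, because it has a section.

Let $\mathfrak M$ be the projective moduli space of semistable sheaves on $Z$ with the Hilbert polynomial of $G$. Finitely many of its points come from $\mathcal N$, and these are isolated. Indeed, if a member of a flat family lies in $\mathcal N$, it is a quotient of some $\mathcal E^r$. By cohomology and base change, so are the nearby members. Being semistable with $\chi=0$, they lie in $\mathcal N$.

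The group $\operatorname{Pic}^0(Z)$ is connected, commutative and affine, and it acts on $\mathfrak M$. By Borel's theorem, it has a fixed point in the connected component of $[G]$. It fixes each stable factor $G'$ of this point. We will show that $G'$ lies in $\mathcal N$, which is a contradiction.

If $G'$ is supported on a proper closed subscheme of $Z$, let $Z'$ be this subscheme. Otherwise, $G'$ is faithful. Since $Z$ is generically Gorenstein, a comparison of multiplicities shows that $G'$ is generically invertible. In this case, put $Z'=\operatorname{Spec}\mathcal End(G')$. The map $\operatorname{Pic}^0(Z)\to\operatorname{Pic}(Z')$ is trivial, because $L\otimes\mathcal O_{Z'}=\mathcal Hom(G',G'\otimes L)$. Its differential $H^1(\mathcal O_Z)\to H^1(\mathcal O_{Z'})$ is surjective.

So in both cases, $H^1(\mathcal O_{Z'})=0$. A non-zero section of $G'$ would therefore generate a subsheaf with positive Euler characteristic. Hence $\mathrm R\Gamma(G')=0$. The reduced components of $Z'$ map isomorphically onto curves $C_i$. By section 3.3, the sheaf $G'$ lies in $\mathcal N$.

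*Step 2: there is an ideal $\mathcal I$ with zero set $C$ such that $\mathcal I/\mathcal I^2$ is globally generated.*

Let $Z_n$ be the $n$-th infinitesimal neighbourhood of $C$, and let $Y_n$ be its closed fibre over $H^0(\mathcal O_{Z_n})$. The ideal of $Y_n$ in $Z_n$ is globally generated, so its $H^1$ vanishes. Hence $H^0(\mathcal O_{Y_n})=\mathbb C$, and $Y_n$ has no embedded points.

Let $l$ be the sum of the multiplicities of $Y_n$, and let $\mathcal V$ be its bundle from Theorem 3.3.1. It has rank $l$, and $\chi(\mathcal V)=0=H^1(\mathcal V)$. So $\mathcal V$ lies in $\mathcal N$ and has length $l^2$. Each simple object occurs once in its top, so it is a quotient of $\mathcal E$. Therefore $l^2\le\dim J(W)$.

It follows that the increasing sequence $(Y_n)$ stabilises. The ideal $\mathcal I$ of its limit has the required property.

*Step 3: the contraction.*

All the sheaves $\mathcal I^n/\mathcal I^{n+1}$ are globally generated, so their $H^1$ vanishes. Therefore finitely many global functions generate $\mathcal I$ on the completion $\hat X$. They make $\hat X$ proper and adic over the formal spectrum of a power series ring. By [EGA, 5.4.5], it is the completion of a regular projective scheme $X'$ over this ring.

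The ring $R=H^0(\mathcal O_{X'})$ is complete local noetherian, and Theorem 3.3.1 applies to $X'\to\operatorname{Spec}R$. The modules of finite length over the contraction algebra form the category $\mathcal N$. So this algebra is finite-dimensional.

Hence, locally over the punctured spectrum, $\mathcal V$ lies in $\operatorname{add}\mathcal O$, and the ample bundle $\det\mathcal V^\vee$ is trivial. So the morphism is finite there, and thus an isomorphism.

Finally, $\omega_{X'}$ has degree zero on each $C_i$, so it is trivial. Thus $R$ is a Gorenstein terminal threefold singularity. By [R], it is an isolated cDV singularity. ∎

## 8. The structure theorem

### 8.1. The statement

**Theorem 8.1.1.** *Let $\mathcal C$ be a Karoubian, Hom-finite triangulated category over $\mathbb C$ with a basic cluster-tilting object $T$ whose endomorphism algebra is connected. The following are equivalent.*

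- i) *There are a complete local isolated cDV singularity $R$ admitting a crepant resolution and a triangle equivalence $\mathcal C\to\mathcal D_{sg}(R)$.*
- ii) *$\mathcal C$ has a dg enhancement with a right 2-Calabi–Yau structure, and the indecomposable summands of $T$ are linearly independent in $K_0(\mathcal C)$.*

**Corollary 8.1.2.** *Let $W$ be a reduced Jacobi-finite potential on a connected symmetric quiver $Q$. Then $J(W)$ is the contraction algebra of a crepant resolution of an isolated cDV singularity $R$, and $\mathcal C_{Q,W}\simeq\mathcal D_{sg}(R)$. The ring $R$ is unique up to isomorphism. In particular, $J(W)$ is a symmetric algebra and $\mathcal C_{Q,W}$ is 2-periodic.*

*Proof.* The category $\mathcal C_{Q,W}$ satisfies ii) by section 3.2. Each basic cluster-tilting object of $\mathcal D_{sg}(R)$ comes from a crepant resolution by [W, section 4]. Uniqueness is the Donovan–Wemyss conjecture, proved in [HK, JM, JKM]. The last assertion holds because $R$ is a hypersurface. ∎

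### 8.2. Proof of the implication from i) to ii) in Theorem 8.1.1

By [TV], the category $\mathcal D_{sg}(R)$ is the cluster category of a potential on the Ext-quiver of the sheaves $\mathcal O_{C_i}(-1)$ on a crepant resolution. The Euler form vanishes on sheaves supported on curves in a threefold. By Serre duality, this quiver is therefore symmetric. Now ii) follows from section 3.2.

### 8.3. Proof of the implication from ii) to i) in Theorem 8.1.1

By section 3.2, we have $\mathcal C\simeq\mathcal C_{Q,W}$, where $Q$ is connected and symmetric. Replace $T$ with the extremal object of section 4.3 and put $J=\operatorname{End}(T)$.

By Theorem 6.1.1 and Propositions 7.2.1 and 7.3.1, the algebra $J$ or its opposite is the contraction algebra of a crepant resolution of an isolated cDV singularity $R$. Since $\mathcal D_{sg}(R)$ is self-dual, $J$ is the endomorphism algebra of a cluster-tilting object $M$ of $\mathcal D_{sg}(R)$.

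In particular, $J$ is self-injective. Hence $\Sigma^2T\cong T$ by [IO], and likewise $\Sigma^2M\cong M$. So $T$ and $M$ are $2\mathbb Z$-cluster-tilting. By the 2-Calabi–Yau property, both $\operatorname{Hom}(T,\Sigma^{-2}T)$ and $\operatorname{Hom}(M,\Sigma^{-2}M)$ are inverse to the bimodule $\operatorname{Hom}_{\mathbb C}(J,\mathbb C)$.

By [JM, Theorem A], a Karoubian, Hom-finite algebraic triangulated category with a basic $2\mathbb Z$-cluster-tilting object is determined by the endomorphism algebra together with this bimodule. We obtain a triangle equivalence $\mathcal C\to\mathcal D_{sg}(R)$. This concludes the proof of Theorem 8.1.1.
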